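\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lm}[defn]{Lemma}
\newtheorem{fact}[defn]{Fact}
\newtheorem{construction}[defn]{Construction}
\newtheorem{remark}[defn]{Remark}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\tM}{\widetilde{M}}

\begin{document}

\title[Left orders, flows and $\R$-covered foliations]{Left orders, flows, and the classification of $\R$-covered foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\varphi$ be a nonsingular flow on a closed manifold $M$ of any dimension.

(a) We prove a non-abelian cross-section theorem: $\varphi$ is transverse to a foliation with a transverse $(\pi_1(M),\R)$ structure if and only if, at each point, its closed pseudo-orbits can be made positive in an action of $\pi_1(M)$ on $\R$.

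(b) If $\varphi$ has a Markov partition, then an action on $\R$ is the holonomy of an $\R$-covered foliation regulated by $\varphi$ if and only if finitely many specified closed orbits move every point upward.

(c) A taut foliation of a closed hyperbolic $3$-manifold is determined up to isotopy by the action on its leaf space. Together with (b), this classifies the $\R$-covered foliations of such a manifold.
\end{abstract}

\section{Introduction}

In this paper foliations have codimension one and are co-oriented. They are of class $C^0$ unless more is stated. Actions on $\R$ are by increasing homeomorphisms.

The L-space conjecture \cite{BGW,J} predicts, among other things, that a closed orientable irreducible $3$-manifold has a taut foliation exactly when its fundamental group is left orderable. The following structure, which goes back to Thurston (cf. \cite[Question 8.1]{Cal3}), connects the two conditions directly.

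\begin{defn}\rm
Let $\F$ be a foliation of a closed manifold $M$, and let $G=\pi_1(M)$ act on the universal cover $\tM$. A \emph{transverse $(\pi_1(M),\R)$ structure} on $\F$ consists of an action $\rho$ of $G$ on $\R$, called the \emph{holonomy}, and an equivariant local homeomorphism from the leaf space of $\widetilde{\F}$ to $\R$. We call $\F$ \emph{$\R$-covered} if this leaf space is homeomorphic to $\R$, and in that case we take the holonomy to be the action on the leaf space. A transverse flow \emph{regulates} $\F$ if every lifted orbit meets every leaf of $\widetilde{\F}$.
\end{defn}

Zhao \cite{Zh} showed that a left order and a fundamental domain produce a foliation with such a structure on a $3$-manifold minus a ball. He gave a test for extending it over the ball. He also showed that in the atoroidal case every $\R$-covered foliation arises in this way, up to a collapsing operation. The test depends on the fundamental domain, so it does not say which orders or actions occur.

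We replace the fundamental domain by a flow. This leads to a question that has been asked in dimension $3$ by Calegari \cite{Cal3}, Zung \cite{Zu}, and Massoni and Zung \cite{MZ}.

\begin{question}\label{Q}
Which flows are transverse to a foliation?
\end{question}

For fibrations over the circle, the answer is the theorem of Schwartzman and Fried \cite{Sc,Fr}: some homomorphism $G\to\R$ must be positive on the recurrent dynamics. That criterion says nothing when $b_1(M)=0$. Our first theorem extends it from homomorphisms to orders.

\begin{defn}\rm
Fix a metric on $M$, and lift it and the flow $\varphi$ to $\tM$. An \emph{$\varepsilon$-chain} is a sequence $x_0,\dots,x_k$ in $\tM$ with $k\geqslant 1$ and $d(\varphi_1x_i,x_{i+1})<\varepsilon$ for all $i<k$. For $x\in\tM$, put
$$S_\varepsilon(x)=\{g\in G \mid \text{there is an $\varepsilon$-chain from $x$ to $gx$}\}.$$
A subset $S\subseteq G$ is \emph{orderable} if there are an action $\rho$ of $G$ on $\R$ and a point $t\in\R$ such that $\rho(g)t>t$ for all $g\in S$.
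\end{defn}

When $G$ is left orderable, $S$ is orderable exactly when it lies in the positive cone of a left order (Fact \ref{realize}).

\begin{thm}\label{A}
For a nonsingular flow $\varphi$ on a closed manifold $M$, the following are equivalent.

(1) $\varphi$ is transverse to a foliation with a transverse $(\pi_1(M),\R)$ structure.

(2) There is $\varepsilon>0$ such that $S_\varepsilon(x)$ is orderable for every $x\in\tM$.
\end{thm}

\begin{remark}\rm
(a) The order in (2) may depend on $x$, and this freedom is needed. Take a Morse--Smale flow on $T^2$ with two closed orbits running in opposite directions. For small $\varepsilon$, each $S_\varepsilon(x)$ consists of positive powers of one of the two orbits, so (2) holds. No single order makes both orbits positive.

(b) If $\varphi$ is nonwandering, for instance volume preserving, then every transverse foliation is taut. So for such flows on $3$-manifolds, Theorem \ref{A} produces taut foliations from left orders.
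\end{remark}

\subsection{The classification of $\R$-covered foliations}

We call $g\in G$ \emph{periodic} if $gx=\varphi_s x$ for some $x\in\tM$ and $s>0$. We write $\rho(g)>\mathrm{id}$ if $\rho(g)t>t$ for all $t\in\R$. Markov flows are defined in Subsection \ref{markov}. They include Anosov flows and transitive pseudo-Anosov flows.

\begin{thm}\label{B}
Let $\varphi$ be a Markov flow on $M$. There are periodic elements $\gamma_1,\dots,\gamma_m$ such that, for every action $\rho$ of $G$ on $\R$, the following are equivalent.

(1) $\rho$ is the holonomy of an $\R$-covered foliation regulated by $\varphi$.

(2) $\rho(g)>\mathrm{id}$ for every periodic $g$.

(3) $\rho(\gamma_j)>\mathrm{id}$ for $j=1,\dots,m$.

The foliation in (1) is unique up to isotopy along the orbits. If $\varphi$ is smooth and $\rho$ acts by $C^r$ diffeomorphisms, $1\leqslant r\leqslant\infty$, then the foliation can be chosen to be $C^r$.
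\end{thm}

We denote the set of these actions by $\mathcal{C}(\varphi)$. Its actions by translations form Fried's cone in $H^1(M;\R)$. Theorem \ref{B} realizes $\rho$ exactly, with no blowing-up or collapsing, and $\rho$ need not be faithful. For example, for a representation into $\widetilde{PSL}_2(\R)$, condition (3) says that $m$ translation numbers are positive, and the resulting foliation is transversely projective.

In dimension $3$ we follow \cite{Zh} in requiring $\R$-covered foliations to be taut.

\begin{thm}\label{C}
Let $M$ be a closed orientable hyperbolic $3$-manifold.

(a) Two taut foliations of $M$ are isotopic if and only if there is a $G$-equivariant, orientation-preserving homeomorphism between the leaf spaces of their lifts to $\tM$.

(b) Holonomy is a bijection
$$\{\R\text{-covered foliations of }M\}/\text{isotopy}\ \longrightarrow\ \Big(\bigcup_{\varphi}\mathcal{C}(\varphi)\Big)\big/\text{conjugacy in }Homeo_+(\R),$$
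where $\varphi$ runs over the pseudo-Anosov flows on $M$.
\end{thm}

Recall that $\gamma>1$ is \emph{cofinal} in a left order if every element lies between two powers of $\gamma$.

\begin{cor}\label{D}
A closed orientable hyperbolic $3$-manifold has an $\R$-covered foliation if and only if, for some pseudo-Anosov flow on it, the elements $\gamma_1,\dots,\gamma_m$ are positive and cofinal in a common left order.
\end{cor}

\subsection{Earlier work and limitations}

The abelian theory is due to Schwartzman, Fried and Sullivan \cite{Sc,Fr,Su}. It has been extended to Lyapunov $1$-forms \cite{FKLZ}, and to surfaces and depth one laminations almost transverse to pseudo-Anosov flows \cite{LMT,HT}.

In dimension $3$, Goodman \cite{Go} studied Question \ref{Q} by means of branched surfaces. Zung \cite{Zu} and Massoni--Zung \cite{MZ} characterize the existence of a transverse foliation by the existence of transverse contact structures of both signs. They propose viewing their sets of boundary slopes as non-abelian fibered faces. Theorems \ref{A} and \ref{B} give conditions in $\pi_1$ instead, and they hold in all dimensions.

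Theorem \ref{C}(b) is an analogue for actions on $\R$ of the Thurston--Fried description of fibrations and of the isotopy theorem of Laudenbach and Blank \cite{LB}. It relies on the regulating flows of Calegari and Fenley \cite{Cal2,Fe}.

Several of our tools are familiar. The maximum in Proposition \ref{tilt} is a finite-time Lax--Oleinik construction. The reduction to simple cycles follows Fried. Straightening a quasi-isometry by the Douady--Earle extension is a standard device.

We do not prove that left orderability implies the existence of a taut foliation, nor Zhao's conjecture in \cite{Zh}, since we assume that a flow is given. Theorem \ref{A} answers Question \ref{Q} only for foliations with a transverse $(\pi_1(M),\R)$ structure. We do not decide whether this is a restriction for nonwandering flows in dimension $3$.

\subsection{Organization}

Section \ref{s2} fixes conventions and states the results that we quote. Section \ref{s3} turns an equivariant function into a foliation. Theorem \ref{A} is proved in Section \ref{s4} and Theorem \ref{B} in Section \ref{s5}. Theorem \ref{C} and Corollary \ref{D} are proved in Section \ref{s6}.

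\section{Preliminaries}\label{s2}

\subsection{Conventions}

$M$ is a closed connected smooth manifold of dimension $n\geqslant2$, and $G$ is the deck group of $\tM$. A \emph{nonsingular flow} is a continuous flow in which every point has a flow box. This is a neighborhood parametrized homeomorphically by $(y,s)\mapsto\varphi_sy$, where $y$ ranges over an open $(n-1)$-disk and $|s|<a$. Smooth flows without fixed points and pseudo-Anosov flows have this property.

A foliation is \emph{transverse} to $\varphi$ if, in each co-oriented foliation chart, the transverse coordinate increases strictly along orbits. Given an action $\rho$, a function $h:\tM\to\R$ is \emph{equivariant} if $h(gx)=\rho(g)h(x)$ for all $g$ and $x$.

\subsection{Actions on the line}

\begin{fact}\label{realize}
(a) Let $G$ act on a nonempty countable totally ordered set $\Omega$, preserving the order. Then there are an action of $G$ on $\R$ and a strictly increasing equivariant map $\Omega\to\R$ whose image is unbounded in each direction in which $\Omega$ has no endpoint.

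(b) If $G$ is left orderable, then $S\subseteq G$ is orderable if and only if it lies in the positive cone of a left order.
\end{fact}

\begin{proof}
(a) With the lexicographic order, $\Omega\times\mathbb{Q}$ is countable, dense and without endpoints. So it is isomorphic to $\mathbb{Q}$. The action of $G$ on the first factor extends to the completion $\R$. Send $\omega$ to $(\omega,0)$.

(b) Given $\rho$ and $t$, order $G$ by the values $\rho(g)t$, and break ties with any left order. For the converse, apply (a) to $\Omega=G$.
\end{proof}

An action on $\R$ does not preserve convex combinations. The next construction supplies a substitute.

\begin{construction}\rm\label{coordinate}
Choose a smooth compactly supported $\chi\geqslant0$ on $\tM$ with $\sum_g\chi(g^{-1}x)=1$. For an action $\rho$, put
$$c(x,t)=\sum_{g\in G}\chi(g^{-1}x)\,\rho(g)^{-1}t .$$
The sum is locally finite. Each $c(x,\cdot)$ is an increasing homeomorphism of $\R$, and
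$$c(gx,\rho(g)t)=c(x,t).$$
Hence the equation $c(x,h(x))=u(x)$ gives a bijection between continuous equivariant functions $h$ on $\tM$ and continuous functions $u$ on $M$. In particular, continuous equivariant functions exist. We write $h_\theta$ for the function that corresponds to $u+\theta$. It is continuous in $(x,\theta)$ and strictly increasing in $\theta$.
\end{construction}

\subsection{Markov flows}\label{markov}

Let $\Sigma$ be the space of bi-infinite edge paths in a finite directed graph $\Gamma$, with shift map $\sigma$. A nonsingular flow $\varphi$ is \emph{Markov} if, for some such $\Sigma$, there are continuous maps $\pi:\Sigma\to M$ and $r:\Sigma\to(0,\infty)$ such that $\varphi_{r(\omega)}\pi(\omega)=\pi(\sigma\omega)$ and every orbit meets $\pi(\Sigma)$.

A Markov partition provides these data. Markov partitions exist for Anosov flows \cite{Bo,Ra} and for transitive pseudo-Anosov flows \cite{Br}. Every pseudo-Anosov flow on a closed atoroidal $3$-manifold is transitive \cite{Mo}.

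Since $\Sigma$ is compact and totally disconnected, $\pi$ has a continuous lift $\widetilde\pi:\Sigma\to\tM$. Define $\ell(\omega)\in G$ by
\begin{equation}\label{label}
\varphi_{r(\omega)}\widetilde\pi(\omega)=\ell(\omega)\,\widetilde\pi(\sigma\omega).
\end{equation}
The function $\ell$ is locally constant. After passing to a higher block presentation, we may assume that it depends only on the edge $\omega_0$.

The \emph{label} of a path $e_1\cdots e_k$ is $\ell(e_1)\cdots\ell(e_k)$. By \eqref{label}, the label of a closed path of positive length is periodic. We let $\gamma_1,\dots,\gamma_m$ be the labels of the simple cycles of $\Gamma$, taken with every possible starting vertex.

\subsection{Taut foliations of hyperbolic $3$-manifolds}

The following results are used only in Section \ref{s6}. In all three, $M$ is a closed orientable hyperbolic $3$-manifold.

\begin{thm}[Calegari \cite{Cal1}, Candel \cite{Can}, Novikov \cite{N}]\label{candel}
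After an isotopy, a taut foliation of $M$ has smooth leaves and a leafwise metric of curvature $-1$. The metric and its leafwise derivatives are continuous on $M$. Each lifted leaf is isometric to $\mathbb{H}^2$, and it meets each transversal in $\tM$ at most once.
\end{thm}

\begin{thm}[Calegari \cite{Cal2}, Fenley \cite{Fe}]\label{CF}
Every $\R$-covered foliation of $M$ is regulated by a transverse pseudo-Anosov flow.
\end{thm}

\begin{thm}[Gabai--Meyerhoff--Thurston \cite{GMT}]\label{GMT}
A homeomorphism of $M$ that is homotopic to the identity is isotopic to the identity.
\end{thm}

We also use the Douady--Earle extension \cite{DE}. It extends each homeomorphism $b$ of $\partial\mathbb{H}^2$ to a homeomorphism $E(b)$ of $\mathbb{H}^2$. The extension commutes with pre- and post-composition by isometries. The point $E(b)(z)$ depends continuously on $(b,z)$, where $b$ carries the uniform topology.

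\section{Constructing a foliation from an equivariant function}\label{s3}

Fix a nonsingular flow $\varphi$ and an action $\rho$.

\begin{lm}\label{levels}
$\varphi$ is transverse to a foliation with a transverse $(\pi_1(M),\R)$ structure of holonomy $\rho$ if and only if some continuous equivariant $f:\tM\to\R$ increases strictly along orbits. Here the map from the leaf space to $\R$ is taken to preserve orientation.
\end{lm}

\begin{proof}
Given the foliation, compose the projection to the leaf space with the local homeomorphism to $\R$.

Conversely, suppose $f$ is given. On a flow box, the map $(y,s)\mapsto(y,f(\varphi_sy))$ is continuous and injective. By invariance of domain, it is a chart. These charts define a foliation of $\tM$ by the components of the level sets of $f$. It is $G$-invariant and transverse to $\varphi$, and $f$ induces a local homeomorphism from its leaf space to $\R$.
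\end{proof}

It is enough to have an increase over one fixed time.

\begin{prop}\label{tilt}
Let $h$ be continuous and equivariant. Suppose that, for some $T>0$, we have $h(\varphi_Tx)>h(x)$ for all $x$. Then some continuous equivariant $f$ increases strictly along orbits.

If $\varphi$ is generated by a smooth vector field $X$ and $\rho$ acts by $C^r$ diffeomorphisms, then $f$ can be chosen to be $C^r$ with $Xf>0$.
\end{prop}

\begin{proof}
The function $c(x,h(\varphi_Tx))-c(x,h(x))$ is positive, continuous and $G$-invariant. So there is $\kappa>0$ such that $h_{\kappa T}(x)<h(\varphi_Tx)$ for all $x$. Put
$$f(x)=\max_{0\leqslant s\leqslant T}h_{\kappa s}(\varphi_{-s}x).$$
Then $f$ is continuous, and it is equivariant because each $\rho(g)$ is increasing.

By the choice of $\kappa$, the term with $s=T$ is smaller than the term with $s=0$. So the maximum is attained at some $s<T$. For $0<\tau\leqslant T-s$ we get
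\begin{equation}\label{gain}
f(\varphi_\tau x)\geqslant h_{\kappa(s+\tau)}(\varphi_{-s}x)>h_{\kappa s}(\varphi_{-s}x)=f(x).
\end{equation}
Thus, on each orbit, $f$ is larger immediately after any point than at that point. Its maximum on a compact orbit segment is therefore attained only at the final point. So $f$ is strictly increasing.

Now assume the smoothness hypotheses. Then $c$ is $C^r$ and $\partial_tc>0$. Define a continuous function $a$ on $M\times\R$ by
$$a(x,c(x,t))=\tfrac{d}{d\tau}\big|_{\tau=0}\,c(\varphi_\tau x,t).$$
If a $C^1$ equivariant function corresponds to $v:M\to\R$, then its $X$-derivative is positive exactly when $Xv>a(\cdot,v)$.

Let $u$ correspond to $f$. By \eqref{gain}, the lower right Dini derivative of $u$ along the flow at $x$ is at least
$$a(x,u(x))+\kappa\,\frac{\partial_tc(x,f(x))}{\partial_tc(\varphi_{-s}x,f(x))}.$$
The quotient is a positive, continuous, $G$-invariant function of $(x,s)\in\tM\times[0,T]$. Hence $Xu\geqslant a(\cdot,u)+\kappa'$ in the sense of distributions, for some $\kappa'>0$.

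Take a finite partition of unity $\{\chi_j\}$ subordinate to smooth flow boxes, and let $\eta>0$. Convolution in the $j$th box gives a smooth function $u_j$ such that, near the support of $\chi_j$,
$$|u_j-u|<\eta\qquad\text{and}\qquad Xu_j>a(\cdot,u)+\kappa'-\eta .$$
Put $v=\sum\chi_ju_j$. Since $\sum X\chi_j=0$,
$$Xv=\sum\chi_j\,Xu_j+\sum(X\chi_j)(u_j-u).$$
For small $\eta$ this exceeds $a(\cdot,v)$. Replace $f$ by the equivariant function corresponding to $v$.
\end{proof}

\section{The proof of Theorem \ref{A}}\label{s4}

Assume (1), and let $f$ be as in Lemma \ref{levels}. The set $\{(x,y)\mid f(y)>f(x)\}$ is open and $G$-invariant, and it contains every pair $(x,\varphi_1x)$. Since $M$ is compact, there is $\varepsilon>0$ such that $d(\varphi_1x,y)<\varepsilon$ implies $f(y)>f(x)$. So $f$ increases along $\varepsilon$-chains. In particular $\rho(g)f(x)>f(x)$ for all $g\in S_\varepsilon(x)$, which is (2).

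For the converse, assume (2). The actions that it provides at different points are unrelated, and we first combine finitely many of them into one.

\subsection{Ordering a net}

Choose $0<\delta<\varepsilon/2$ such that $d(x,x')<\delta$ implies $d(\varphi_1x,\varphi_1x')<\varepsilon/2$. Choose points $v_1,\dots,v_N$ in distinct $G$-orbits such that the open $\delta$-balls about the points of $V=G\{v_1,\dots,v_N\}$ cover $\tM$. For $u,v\in V$, draw an edge $u\to v$ if $d(\varphi_1u,v)<\varepsilon$. Directed paths of positive length in this $G$-invariant graph are $\varepsilon$-chains.

\begin{prop}\label{net}
There are an action $\rho$ of $G$ on $\R$ and an equivariant map $p:V\to\R$ such that $p(u)<p(v)$ for every edge $u\to v$.
\end{prop}

\begin{proof}
For each $i$, choose an action $\rho_i$ and a point $t_i$ with $\rho_i(g)t_i>t_i$ for all $g\in S_\varepsilon(v_i)$. Write $u\preceq v$ if there is a directed path from $u$ to $v$, possibly of length zero. Put
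$$A_i(v)=\{t\in\R\mid t\leqslant\rho_i(g)t_i\text{ for some }g\in G\text{ with }gv_i\preceq v\}.$$
Each $A_i(v)$ is a downward closed subset of $\R$, and such subsets are totally ordered by inclusion. We keep the set rather than its supremum, since we need to know whether the supremum is attained. Clearly $A_i(gv)=\rho_i(g)A_i(v)$, and $A_i(u)\subseteq A_i(v)$ for every edge $u\to v$.

We claim that this inclusion is strict when $v\in Gv_i$. By equivariance we may take $v=v_i$. Then $t_i\in A_i(v_i)$. Suppose that also $t_i\in A_i(u)$. Then there is $g$ with $gv_i\preceq u$ and $\rho_i(g)t_i\geqslant t_i$. Appending the edge $u\to v_i$ gives an $\varepsilon$-chain from $gv_i$ to $v_i$, so $g^{-1}\in S_\varepsilon(v_i)$. Hence $\rho_i(g^{-1})t_i>t_i$, that is, $t_i>\rho_i(g)t_i$. This contradiction proves the claim.

Let $\Omega$ be the set of tuples $A(v)=(A_1(v),\dots,A_N(v))$ with $v\in V$, ordered lexicographically. It is countable. The group $G$ acts on it through $\rho_i$ in the $i$th coordinate, preserving the order. Along an edge no coordinate decreases, and by the claim at least one increases. So $A(u)<A(v)$ for every edge $u\to v$. Now compose $A$ with the map of Fact \ref{realize}(a).
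\end{proof}

\subsection{From the net to a foliation}

Let $c$ be given by Construction \ref{coordinate} for the action $\rho$ of Proposition \ref{net}. Choose a $G$-invariant partition of unity $\{\chi_v\}_{v\in V}$ with $\chi_v$ supported in the $\delta$-ball about $v$. Define $h$ by
$$c(x,h(x))=\sum_{v\in V}\chi_v(x)\,c(x,p(v)).$$
The right side is continuous and $G$-invariant, so $h$ is continuous and equivariant. Moreover, $h(x)$ lies between the least and the greatest value of $p$ on the points of $V$ within distance $\delta$ of $x$.

Let $x\in\tM$. There is $u\in V$ with $d(u,x)<\delta$ and $h(x)\leqslant p(u)$. There is also $v\in V$ with $d(v,\varphi_1x)<\delta$ and $h(\varphi_1x)\geqslant p(v)$. Then
$$d(\varphi_1u,v)<\varepsilon/2+\delta<\varepsilon,$$
so $u\to v$ is an edge. Therefore
$$h(x)\leqslant p(u)<p(v)\leqslant h(\varphi_1x).$$
Proposition \ref{tilt} and Lemma \ref{levels} now give (1). This completes the proof of Theorem \ref{A}. \qed

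\subsection{The obstruction}

Sullivan's form of the abelian theorem says that the only obstruction to a cross-section is a null-homologous cycle directed by the flow. Conrad's compactness argument for orders \cite{Co} gives the corresponding statement here.

\begin{cor}
Condition (1) of Theorem \ref{A} fails if and only if, for every $\varepsilon>0$, there are $x\in\tM$ and $g_1,\dots,g_k\in G$ with the following property:

$\bullet$ For every choice of signs $e_i=\pm1$, the identity is a product of elements of $S_\varepsilon(x)\cup\{g_1^{e_1},\dots,g_k^{e_k}\}$ with at least one factor in $S_\varepsilon(x)$.
\end{cor}

\begin{proof}
By Theorem \ref{A}, it suffices to show that $S=S_\varepsilon(x)$ is orderable if and only if no such $g_1,\dots,g_k$ exist.

If $S$ is orderable by means of $\rho$ and $t$, choose the signs so that $\rho(g_i^{e_i})t\geqslant t$. Every product of the stated form then moves $t$ upward, so it is not the identity.

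Conversely, suppose that every finite subset of $G$ has signs for which no such product is trivial. By compactness of $\{\pm1\}^G$, there are signs $e(g)$ that work for all of $G$ at once. Let $P$ be the monoid generated by $S$ and all the $g^{e(g)}$. Then $P\cup P^{-1}=G$ and $S\cap P^{-1}=\emptyset$. So $P$ defines a $G$-invariant total order on $G/(P\cap P^{-1})$, in which every element of $S$ moves the trivial coset upward. Apply Fact \ref{realize}(a).
\end{proof}

\section{$\R$-covered foliations regulated by a flow}\label{s5}

We prove Theorem \ref{B}, using the notation of Subsection \ref{markov}.

\begin{lm}\label{long}
Suppose that $\rho(\gamma_j)>\mathrm{id}$ for all $j$, and let $A,B\in\R$. Then $\rho(w)A>B$ for the label $w$ of every sufficiently long path in $\Gamma$.
\end{lm}

\begin{proof}
Deleting a simple cycle from a path changes its label from $\alpha\gamma_j\beta$ to $\alpha\beta$. Since $\rho(\alpha\gamma_j\beta)t>\rho(\alpha\beta)t$ for all $t$, this lowers the action of the label pointwise. Repeated deletion reduces any path to a simple path, possibly empty. It reduces any nonempty closed path to a simple cycle.

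Put $\mu(t)=\min_j\rho(\gamma_j)t$. Let $\nu(t)$ be the minimum of $\rho(\alpha)t$ over the labels $\alpha$ of the finitely many simple paths, including the empty one. Both $\mu$ and $\nu$ are increasing homeomorphisms of $\R$, and $\mu(t)>t$ for all $t$.

Given $k$, every sufficiently long path visits some vertex $k+1$ times. Such a path consists of an initial path, $k$ nonempty closed paths, and a final path. So its label satisfies
$$\rho(w)A\geqslant\nu\big(\mu^k(\nu(A))\big).$$
Since $\mu$ has no fixed point, the right side tends to $+\infty$ with $k$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{B}]
(1)$\Rightarrow$(2). Let $f:\tM\to\R$ be the projection to the leaf space, and suppose $gx=\varphi_sx$ with $s>0$. For each point $y$ on the orbit of $x$ we have $gy=\varphi_sy$, so $\rho(g)f(y)>f(y)$. Since $\varphi$ regulates the foliation, $f$ maps this orbit onto $\R$. Hence $\rho(g)>\mathrm{id}$.

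(2)$\Rightarrow$(3). Each $\gamma_j$ is periodic.

(3)$\Rightarrow$(1). Put $R=\max r$ and $K=\varphi_{[0,R]}\widetilde\pi(\Sigma)$, a compact set. Every $x\in\tM$ can be written as $g\varphi_a\widetilde\pi(\omega)$ with $0\leqslant a<r(\omega)$. By \eqref{label}, for every $T>0$,
\begin{equation}\label{track}
x\in gK,\qquad\varphi_Tx\in gwK,\qquad\varphi_{-T}x\in g(w')^{-1}K,
\end{equation}
where $w$ and $w'$ are labels of paths of length at least $T/R-1$.

Let $h$ be any continuous equivariant function. Apply Lemma \ref{long} with $A=\min_Kh$ and $B=\max_Kh$. For large $T$ and all $x$, we obtain
$$h(\varphi_Tx)\geqslant\rho(g)\rho(w)A>\rho(g)B\geqslant h(x).$$
By Proposition \ref{tilt}, some continuous equivariant $f$ increases strictly along orbits. Under the smoothness hypotheses we may take $f$ to be $C^r$ with $Xf>0$. Let $\F$ be the foliation given by Lemma \ref{levels}.

By \eqref{track},
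$$f(\varphi_Tx)\geqslant\rho(g)\rho(w)\big(\min\nolimits_Kf\big),\qquad f(\varphi_{-T}x)\leqslant\rho(g)\rho(w')^{-1}\big(\max\nolimits_Kf\big).$$
By Lemma \ref{long}, these bounds tend to $+\infty$ and $-\infty$ respectively as $T\to\infty$. So $f$ maps every orbit homeomorphically onto $\R$.

Flowing each point to the level $t$ is then a continuous retraction $\tM\to f^{-1}(t)$. Hence $f^{-1}(t)$ is connected and is a single leaf. Thus $f$ identifies the leaf space with $\R$, the holonomy is $\rho$, and $\varphi$ regulates $\F$. A closed orbit of $\varphi$ meets every leaf, so $\F$ is taut.

For uniqueness, let $f_0$ and $f_1$ be the projections to the leaf spaces of two foliations as in (1), both equivariant for $\rho$. Define $s(x)$ by $f_1(\varphi_{s(x)}x)=f_0(x)$. The function $s$ is continuous and $G$-invariant. On each lifted orbit, $\tau\mapsto\tau+s(\varphi_\tau x)$ is an increasing homeomorphism of $\R$. The same is then true of $\tau\mapsto\tau+\theta s(\varphi_\tau x)$ for $0\leqslant\theta\leqslant1$. So the maps $x\mapsto\varphi_{\theta s(x)}x$ descend to an isotopy of $M$ along the orbits, which carries the first foliation to the second.
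\end{proof}

\section{The classification}\label{s6}

In this section $M$ is a closed orientable hyperbolic $3$-manifold.

\subsection{The proof of Theorem \ref{C}(a)}

An isotopy lifts to an equivariant isotopy of $\tM$, so the condition is necessary.

Conversely, let $\F_0$ and $\F_1$ be taut foliations whose leaf spaces are identified with one oriented $G$-space $L$. Let $\lambda_0,\lambda_1:\tM\to L$ be the two projections. We give both foliations the metrics of Theorem \ref{candel}. The space $L$ need not be Hausdorff, so we work over small intervals in it.

\begin{fact}\label{trivial}
Each point of $L$ lies in an open interval $J$ for which there are homeomorphisms $u_i:J\times\mathbb{H}^2\to\lambda_i^{-1}(J)$, $i=0,1$, taking each $\{t\}\times\mathbb{H}^2$ isometrically onto $\lambda_i^{-1}(t)$.
\end{fact}

\begin{proof}
Choose a short transversal to $\widetilde\F_i$ over $J$, and a continuous leafwise orthonormal frame along it. The leafwise exponential map defines $u_i$. It is continuous, by continuous dependence for the geodesic equation. It is bijective by Theorem \ref{candel}. So it is a homeomorphism by invariance of domain.
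\end{proof}

\begin{lm}\label{qi}
There is a continuous equivariant map $\Psi:\tM\to\tM$ with $\lambda_1\Psi=\lambda_0$. Its restrictions $\lambda_0^{-1}(t)\to\lambda_1^{-1}(t)$ are quasi-isometries, with constants independent of $t$.
\end{lm}

\begin{proof}
Choose finitely many continuous, compactly supported functions $\chi_j\geqslant0$ with $\sum_{j,g}\chi_j(g^{-1}x)=1$. Take the supports so small that $\lambda_0(\operatorname{supp}\chi_j)$ lies in an open interval over which $\lambda_1$ has a continuous section $\sigma_j$.

Whenever $\chi_j(g^{-1}x)>0$, the point $g\,\sigma_j(\lambda_0(g^{-1}x))$ lies in the hyperbolic plane $\lambda_1^{-1}(\lambda_0(x))$. Let $\Psi(x)$ be the center of mass of these finitely many points, with weights $\chi_j(g^{-1}x)$. Then $\Psi$ is equivariant and $\lambda_1\Psi=\lambda_0$. It is continuous by Fact \ref{trivial}. Exchanging the roles of the two foliations gives a continuous equivariant $\Psi'$ with $\lambda_0\Psi'=\lambda_1$.

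Consider two functions of $x$:

$\bullet$ the leafwise diameter of the image under $\Psi$ of the closed leafwise unit ball about $x$;

$\bullet$ the leafwise distance from $x$ to $\Psi'\Psi(x)$.

Both are $G$-invariant, and both are locally bounded by Fact \ref{trivial}. Hence both are bounded. The same holds with $\Psi$ and $\Psi'$ exchanged. So on leaves, $\Psi$ and $\Psi'$ are uniformly coarsely Lipschitz and are uniform coarse inverses of each other.
\end{proof}

The restriction of $\Psi$ to $\lambda_0^{-1}(t)$ induces a homeomorphism $b_t$ between the ideal circles of $\lambda_0^{-1}(t)$ and $\lambda_1^{-1}(t)$. Define $\Phi:\tM\to\tM$ to be the Douady--Earle extension $E(b_t)$ on each leaf $\lambda_0^{-1}(t)$. Then $\Phi$ is a bijection with $\lambda_1\Phi=\lambda_0$. It is equivariant because the extension is natural under isometries.

To see that $\Phi$ is continuous, use the coordinates of Fact \ref{trivial}. There $\Psi$ is a family of quasi-isometries $\psi_t:\mathbb{H}^2\to\mathbb{H}^2$ with uniform constants, and $\psi_t(z)$ is continuous in $(t,z)$. By the Morse lemma, the boundary maps $b_t$ vary continuously in the uniform topology. So $E(b_t)(z)$ is continuous in $(t,z)$.

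Thus $\Phi$ descends to a continuous bijection of $M$, which is a homeomorphism. It carries $\F_0$ to $\F_1$ and respects the co-orientations. Since $\Phi$ commutes with $G$ and $M$ is aspherical, this homeomorphism is homotopic to the identity. By Theorem \ref{GMT}, it is isotopic to the identity. \qed

\subsection{The proofs of Theorem \ref{C}(b) and Corollary \ref{D}}

Every pseudo-Anosov flow on $M$ is Markov, by Subsection \ref{markov}. By Theorem \ref{CF}, the holonomy of an $\R$-covered foliation lies in $\mathcal{C}(\varphi)$ for some pseudo-Anosov flow $\varphi$. By Theorem \ref{B}, every action in such a set $\mathcal{C}(\varphi)$ occurs. By Theorem \ref{C}(a), the conjugacy class of the action determines the foliation up to isotopy. This proves Theorem \ref{C}(b).

For Corollary \ref{D}, suppose first that $M$ has an $\R$-covered foliation, with holonomy $\rho\in\mathcal{C}(\varphi)$. Since $G$ acts nontrivially on $\R$, it is left orderable \cite[Theorem 3.2]{BRW}. Order $G$ by the values $\rho(g)0$, and break ties with any left order. As $\rho(\gamma_j)>\mathrm{id}$, we have $\rho(\gamma_j)^k0\to\pm\infty$ when $k\to\pm\infty$. So each $\gamma_j$ is positive and cofinal.

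Conversely, suppose that each $\gamma_j$ is positive and cofinal in a common left order. Apply Fact \ref{realize}(a) to $\Omega=G$. In the resulting action, the $\gamma_j$-orbit of the image of $1$ is increasing and is unbounded in both directions. So $\rho(\gamma_j)>\mathrm{id}$ for all $j$, and Theorem \ref{B} gives an $\R$-covered foliation. \qed

\end{document}
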